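\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\cm}{\mathscr C}
\newcommand{\w}{\mathscr W}
\newcommand{\gr}{\mathscr G}
\newcommand{\qt}{\mathscr Q}
\newcommand{\qc}{q_{\mathrm{cr}}}
\newcommand{\qr}{q_{\mathrm{tr}}}
\newcommand{\yc}{y_{\mathrm{cr}}}
\newcommand{\yr}{y_{\mathrm{tr}}}
\DeclareMathOperator{\dv}{div}
\setlist[enumerate]{label=\textup{(\alph*)}}

\title{A threshold for the overturning of steady water waves\\ with adverse vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
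We ask how much adverse vorticity it takes to overturn a steady
two-dimensional gravity wave of finite depth. Up to a constant factor, the
answer is given by one dimensionless number $N$, which depends only on
gravity and the vorticity function. If $N\le 1/50$, every periodic or
solitary wave without stagnation points is inclined at less than $73^\circ$.
If $N\ge10^6$, the vorticity vanishes at the bed and the period is not too
short, then the continuum that bifurcates from laminar flow contains
overturning waves with no stagnation point. In this case the continuum of
Constantin and Strauss never approaches stagnation. It reaches a smooth wave
with a vertical tangent instead. The number $N$ is controlled by the $L^3$
norm of the vorticity function but by no $L^r$ norm with $r<3$. In particular,
an arbitrarily weak shear layer at the surface is enough to make Stokes waves
overturn.
\end{abstract}

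\section{Introduction}\label{sec:intro}

A Stokes wave cannot be very steep. The irrotational family ends at a wave
whose crest is a stagnation point with sides inclined at $30^\circ$, and by a
theorem of Amick \cite{amick} no member of the family is inclined at more than
$31.15^\circ$. Strauss and Wheeler \cite{sw} asked how much of this survives
in the presence of vorticity. They obtained a bound of $45^\circ$ for a large
class of waves with favorable vorticity. They also pointed out that adverse
vorticity must behave differently, since Gerstner's waves become vertical and
computed waves overturn \cite{tp}.

The adverse case raises two basic questions. The first is how much vorticity
is needed to destroy the bound on the slope. The second concerns the continuum
of periodic waves constructed by Constantin and Strauss \cite{cs}. Along it
the horizontal velocity $u$ relative to the wave is negative but comes
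arbitrarily close to zero. This is usually described as an approach to
stagnation. Stagnation is indeed what is seen in the computations of
\cite{ks}, and what has been proved for certain favorable vorticities; see
\cite{varv,kl}. But $u$ also vanishes wherever the profile is vertical. Does
the continuum always stagnate?

We use the sign conventions of \cite{sw}. The stream function $\psi$ increases
from $0$ on the free surface to $m$ on the bed, the vorticity is
$\gamma(\psi)$, and \emph{adverse} means $\gamma\ge0$. Set
\begin{equation}\label{eq:N}
  \Gamma(p)=\int_0^p\gamma(s)\,ds,\qquad
  N=\sup_{0<p\le m}\frac{\Gamma(p)}{(gp)^{2/3}} .
\end{equation}
The numerator is the amount by which the Bernoulli constant of the streamline
$\psi=p$ falls short of that of the surface. The denominator is, up to a
factor, the kinetic energy with which that streamline passes under the crest
of an extreme Stokes wave. In outline, our result is the following.

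\begin{theorem}\label{thm:intro}
Let $\gamma\ge0$ be smooth.
\begin{enumerate}
\item If $N\le1/50$, then the streamlines of every periodic or solitary wave
without stagnation points are inclined at less than $73^\circ$. No symmetry or
monotonicity is assumed.
\end{enumerate}
Suppose in addition that $\gamma(m)=0$, and that the period is long enough or
the rotational layer thin enough for \eqref{eq:long} to hold. Let $\cm$ be the
continuum of periodic waves without stagnation points that bifurcates from
laminar flow.
\begin{enumerate}[resume]
\item If $N\le 1/50$, then the speed at the crest comes arbitrarily close to
zero along $\cm$.
\item If $N\ge10^6$, then $\cm$ contains overturning waves. Along the
Constantin--Strauss continuum the relative speed is bounded away from zero
throughout the fluid, and the slope is unbounded.
\end{enumerate}
\end{theorem}

So the answer to the second question is no. A large value of $N$ does not
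require a strongly sheared current, as the next statement shows.

\begin{corollary}\label{cor:weak}
Fix $g$, $m$ and the period. If $\gamma\ge0$ and
$\|\gamma\|_{L^3(0,m)}\le g^{2/3}/50$, then no wave without stagnation points
is inclined at $73^\circ$ or more. For each $r\in[1,3)$, however, there are
smooth $\gamma\ge0$, with arbitrarily small $L^r$ norm and supported in an
arbitrarily thin surface layer, for which $\cm$ contains overturning waves.
\end{corollary}

The constants in Theorem~\ref{thm:intro} are surely far from optimal, and we
do not decide what happens for intermediate $N$. Constant adverse vorticity is
covered by (a) but not by (b) or (c), because it allows stagnation on the bed.

So and Strauss \cite{ss} extended the method of \cite{sw} to sufficiently
small adverse vorticity. Their angle, slightly above $45^\circ$, is better
than ours, but it concerns symmetric monotone waves in a continuum and does not
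identify the scale \eqref{eq:N}. Global bifurcation theories that permit
overturning were developed in \cite{csv,ww}; they leave open whether it
happens. Overturning gravity waves have been constructed for weak gravity by
Hur and Wheeler \cite{hw} and by D\'avila, del Pino, Musso and Wheeler
\cite{dpmw}, and on a bifurcation branch by Cadiot and Haziot \cite{ch}. All of
these have constant vorticity. We know of no earlier construction of an
overturning pure gravity surface wave that is free of stagnation points. For
internal bores in a two-layer fluid, Chen, Walsh and Wheeler \cite{cww} proved
that the slope blows up along a branch. Our overall strategy, of excluding
every other way for the branch to end, is the same as theirs.

We do not exclude stagnant crests directly. Instead we show in
Section~\ref{sec:gap} that when $N$ is large there is one value of the crest
speed that no monotone wave can have unless it overturns. At that speed the top
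of the wave would be a tall narrow spike, and a momentum balance shows that
gravity is too weak to turn the flow around inside it. The narrowness comes from
sliding a radial subsolution, a device familiar from \cite{bcn,rrs}. Laminar
flows lie above the forbidden speed, so the continuum cannot stagnate at the
crest without overturning first. In Section~\ref{sec:exist} we prove that it
cannot degenerate in any other way, and we continue it past the vertical
tangent. Section~\ref{sec:slope} contains the bound on the slope for small $N$.
Both halves of the argument rely on inequalities for the pressure, which are
collected in Section~\ref{sec:pressure}. They develop the maximum principles of
\cite[Section~5]{sw} and \cite{varv}. The new point is that their constants
involve only $N$, and not the size of $\gamma$ or of its derivatives.

\section{A gap in the crest speed}\label{sec:gap}

Throughout the paper $g,m>0$ and $\gamma\in C^\infty[0,m]$ are fixed, with
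$\gamma\ge0$. A \emph{wave} consists of a smooth simple curve $S$ in
$\{y>0\}$, the region $\Omega$ between $S$ and the bed $B=\{y=0\}$, a smooth
function $\psi\colon\overline\Omega\to[0,m]$ and a constant $Q$ such that
\begin{subequations}\label{eq:ww}
\begin{alignat}{2}
  \Delta\psi&=-\gamma(\psi)&\quad&\text{in }\Omega,\\
  \psi=0,\quad \tfrac12|\nabla\psi|^2+gy&=Q&&\text{on }S,\\
  \psi&=m&&\text{on }B,\\
  q:=|\nabla\psi|&>0&&\text{in }\overline\Omega. \label{eq:nostag}
\end{alignat}
\end{subequations}
Thus \emph{the absence of stagnation points is part of the definition}, but $S$
need not be a graph. Unless they are called solitary, waves are $2L$-periodic
in $x$. A wave is \emph{laminar} if it does not depend on $x$.

The relative velocity is $\mathbf u=(u,v)=(\psi_y,-\psi_x)$. Put
\begin{equation}\label{eq:W}
  Y=\frac Qg-y,\qquad W=q^2+2\Gamma(\psi),\qquad P=gY-\tfrac12W .
\end{equation}
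Then $P$ is the pressure in excess of atmospheric: it vanishes on $S$, and
$(\mathbf u\cdot\nabla)\mathbf u+\nabla P=(0,-g)$. On $S$ we have
$q^2=W=2gY$. Hence $Y>0$ in $\overline\Omega$, and the speed on $S$ is least at
the highest points and greatest at the lowest. We denote these speeds by
$\qc,\qr$ and the corresponding heights by $\yc,\yr$. The wave height
$H=\yc-\yr$ satisfies $2gH=\qr^2-\qc^2$.

Define the continuous angle $\theta$ by
\[
  (u,v)=q(-\cos\theta,\sin\theta),\qquad \theta=0\text{ on }B.
\]
The streamlines have unit tangent $\mathbf t=(\cos\theta,-\sin\theta)$ and unit
normal $\mathbf n=(\sin\theta,\cos\theta)$, which points out of the fluid on
$S$. We write $\pa_s$ and $\pa_n$ for the derivatives in these directions.
Incompressibility reads $\pa_sq=q\,\pa_n\theta$, so Euler's equation
$\nabla W=2(\mathbf u\cdot\nabla)\mathbf u$ becomes
$\pa_sW=2q^2\pa_n\theta$, $\pa_nW=-2q^2\pa_s\theta$. Equivalently,
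\begin{equation}\label{eq:CR}
  W_x=2q^2\theta_y,\qquad W_y=-2q^2\theta_x .
\end{equation}
Eliminating $W$, and differentiating $W=2gY$ along $S$, we get
\begin{equation}\label{eq:theta}
  \dv(q^2\nabla\theta)=0\ \text{ in }\Omega,\qquad
  q^2\pa_n\theta=g\sin\theta\ \text{ on }S .
\end{equation}
The interior equation is the one used by Hamel and Nadirashvili \cite{hn}.

A wave is \emph{symmetric} if it is invariant under $x\mapsto-x$. We then let
$\Omega^+$ and $S^+$ be the parts of $\Omega$ and $S$ in $0<x<L$, and note that
$\theta=0$ on $\pa\Omega^+\setminus S^+$. Two symmetric waves are regarded as
close if a periodic symmetric diffeomorphism, $C^3$ close to the identity,
carries one fluid domain to the other and makes the stream functions $C^3$
close.

\begin{definition}
A symmetric wave is \emph{monotone} if $0<\theta<\pi$ in $\Omega^+\cup S^+$. It
\emph{overturns} if $u$ takes both signs on $S$. We denote by $\gr$ the set of
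monotone waves that do not overturn.
\end{definition}

For a wave in $\gr$ the maximum principle gives $\theta\le\pi/2$, that is,
\begin{equation}\label{eq:signs}
  u\le0\le v\quad\text{in }\overline{\Omega^+}.
\end{equation}
Along $S^+$, from the crest at $x=0$ to the trough at $x=L$, the coordinate $x$
is nondecreasing and $y$ is strictly decreasing. Vertical tangents are allowed.

If $N>0$, the supremum in \eqref{eq:N} is attained at some $p_*\in(0,m]$, since
the quotient tends to zero with $p$. If $\gamma(m)=0$, the quotient has negative
derivative at $m$, and so $p_*<m$.

\begin{theorem}\label{thm:gap}
Suppose that $\gamma(m)=0$ and $N\ge10^6$. Then no wave in $\gr$, of any
period, has $\qc^2=\frac12\Gamma(p_*)$. Consequently, if a connected set
consists of laminar flows and waves in $\gr$, and contains a laminar flow, then
all its members satisfy $\qc^2>\frac12\Gamma(p_*)$.
\end{theorem}

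For the rest of this section we assume the hypotheses of the theorem, and choose
the units of length and time so that $p_*=1$ and $\Gamma(p_*)=1$. Then
\begin{equation}\label{eq:units}
  m>1,\qquad g=N^{-3/2},\qquad \Gamma(p)\le p^{2/3}\quad\text{for }0\le p\le m .
\end{equation}
The first of two lemmas says that the slow part of the surface is narrow.

\begin{lemma}\label{lem:narrow}
For every wave in $\gr$ we have $\qr^2\ge4/3$, and the part of $S^+$ on which
$q^2<4/3$ lies in $x<8$.
\end{lemma}

\begin{proof}
Define $\rho\ge0$ on $[0,1]$ by
\[
  \rho(\phi)^2=2\big(1-\Gamma(\phi)\big)-\tfrac23(1-\phi).
\]
Since $1-\Gamma(\phi)\ge1-\phi^{2/3}\ge\frac23(1-\phi)$, we have
$\frac23(1-\phi)\le\rho^2\le2$. Also $\rho(0)^2=4/3$. Let
\[
  R=5+\int_0^1\frac{ds}{\rho(s)}\le5+\sqrt6<8 .
\]
On the closed disc of radius $R$ define a radial $C^1$ function $\phi$ by
$\phi=1$ for $r\le5$ and by $r=5+\int_\phi^1ds/\rho(s)$ for $5\le r\le R$. It
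vanishes at $r=R$. In the open annulus $\phi'=-\rho(\phi)$, so that
\begin{equation}\label{eq:sub}
  \Delta\phi+\gamma(\phi)=\frac13-\frac{\rho(\phi)}r
  \ge\frac13-\frac{\sqrt2}5>0 .
\end{equation}

Extend $\psi$ by $m$ below the bed. Place the disc below the bed with its center
on $x=0$, and raise it until it first meets $S$. Initially $\psi>\phi$ on the
disc, and we claim that this persists until the disc meets $S$. Otherwise there
is a first position at which $\psi-\phi$ has a zero minimum. The minimum point is
above the bed because $m>1$. It is not on the rim of the disc, where
$\psi>0=\phi$. It is not in $r\le5$, where $\nabla\phi=0\ne\nabla\psi$. So it
lies in the open annulus, and there \eqref{eq:sub} gives $\Delta(\psi-\phi)<0$,
which is impossible at a minimum.

Therefore $\psi\ge\phi$ on the disc in its final position. At a point where the
rim meets $S$ both functions vanish, and so $q^2\ge\rho(0)^2=4/3$ there. This
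point has $|x|\le R$. By symmetry and periodicity there is a point of
$\overline{S^+}$ with the same speed and $x\le R$. The lemma follows because $q$
is increasing and $x$ is nondecreasing along $S^+$.
\end{proof}

\begin{lemma}\label{lem:momentum}
For a wave in $\gr$ and $0<k<H$, let $D$ be the part of $\Omega^+$ above the line
$y=\yc-k$. If $D$ lies in $x<b$, then
\[
  \iint_Dv^2\le\iint_Du^2+\tfrac12gbk^2 .
\]
\end{lemma}

\begin{proof}
Let $\xi=(-x,\,y-\yc+k)$. By Euler's equation,
\[
  \dv\big((\mathbf u\cdot\xi)\,\mathbf u+P\xi\big)=v^2-u^2-g(y-\yc+k).
\]
The field on the left has no flux through the free surface, nor through $x=0$,
where $v=0$. Its outward flux through the horizontal base of $D$ is
$\int xuv\,dx$, which is nonpositive by \eqref{eq:signs}. Now integrate over $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Suppose that a wave in $\gr$ has $\qc^2=1/2$. Take $k=1/(400g)$. By
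Lemma~\ref{lem:narrow} we have $2gH\ge5/6$, so $k<H$. In the region $D$ of
Lemma~\ref{lem:momentum} we have $2gY\le\frac12+\frac1{200}<1$. Hence $D$ lies in
$x<8$, again by Lemma~\ref{lem:narrow}.

We first bound $\iint_Du^2$ independently of $k$. By
Theorem~\ref{thm:pressure}(b) and \eqref{eq:units},
\[
  q^2\le1+7\psi^{2/3}\le9(1+\psi)^{2/3}\quad\text{in }D,
\]
so that $|\nabla(1+\psi)^{2/3}|\le2$. Each point of $D$ is joined to $S^+$ by a
horizontal segment in $D$ of length less than $8$. Thus $(1+\psi)^{2/3}\le17$,
which gives $\psi\le70$ and $q\le13$ in $D$. Since $\psi_y\le0$, we can integrate
$|\psi_y|$ along vertical lines to get
\[
  \iint_Du^2\le13\iint_D|\psi_y|\le13\cdot70\cdot8=7280 .
\]

On the other hand, the kinetic energy in $D$ grows with $k$. By
Theorem~\ref{thm:pressure}(a), wherever $\psi\le1/25$ we have
\[
  q^2\ge\tfrac12-2\psi^{2/3}\ge\tfrac14 .
\]
So each streamline $\psi=p$ with $0<p\le1/25$ crosses $x=0$ less than one unit
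below the crest. It reaches $x=L$ below the trough. Its length inside $D$ is
therefore at least $k-1$, and the coarea formula gives
\[
  \iint_Dq^2\ge\frac1{25}\cdot\frac12\,(k-1).
\]
Combining the two estimates with Lemma~\ref{lem:momentum}, we find
\[
  \frac{k-1}{50}\le2\cdot7280+4gk^2=14560+\frac k{100}.
\]
Hence $k<1.5\cdot10^6$ and $N^{3/2}=400k<6\cdot10^8$, contrary to $N\ge10^6$.

For the last assertion, observe that a laminar flow has $W\equiv\qc^2$, and hence
$\qc^2>2\Gamma(m)\ge2\Gamma(p_*)$, and that $\qc$ depends continuously on the
wave.
\end{proof}

\section{Existence of overturning waves}\label{sec:exist}

In this section we assume that $\gamma=0$ on $[\ell,m]$ for some $\ell\in(0,m]$.
The choice $\ell=m$ just means that $\gamma(m)=0$. We put
\[
  E=\Gamma(m),\qquad c_*^2=8E+(10gm)^{2/3},
\]
and we assume that
\begin{equation}\label{eq:long}
  gL^3>2\pi^2\ell\,c_*\Big(L+\frac{c_*^2}{2g}\Big).
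\end{equation}
For a given $\gamma$ this holds for all large $L$. For given $L$ and bounded $E$
it holds for all small $\ell$.

The laminar flows are parametrized by $\lambda=\qc^2>2E$. The streamline
$\psi=p$ has speed and height
\[
  q(p)=\sqrt{\lambda-2\Gamma(p)},\qquad h(p;\lambda)=\int_p^m\frac{ds}{q(s)},
\]
and $Q=\qt(\lambda):=\lambda/2+gh(0;\lambda)$. Because $\gamma(m)=0$, we have
$E-\Gamma(p)\le C(m-p)^2$. So the depth $h(0;\lambda)$ tends to infinity as
$\lambda\searrow2E$. The strictly convex function $\qt$ has its minimum at the
point $\lambda_0$ where $g\int_0^mq^{-3}\,dp=1$, and it maps $(2E,\lambda_0)$
homeomorphically onto $(\qt(\lambda_0),\infty)$.

To keep track of monotonicity we use an eigenvalue. For a symmetric wave with
$|\theta|<\pi$, let $\mu_1<\mu_2\le\cdots$ be the min-max values of the quotient
\begin{equation}\label{eq:rayleigh}
  \iint_{\Omega^+}q^2|\nabla\zeta|^2\Big/\;
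  g\int_{S^+}\frac{\sin\theta}{\theta}\,\zeta^2\,ds,
  \qquad \zeta=0\text{ on }\pa\Omega^+\setminus S^+ .
\end{equation}
These are the eigenvalues of a Steklov problem with positive coefficients, and
they depend continuously on the wave. The first is simple, and it is the only one
whose eigenfunction does not change sign. If the wave is not laminar, then
\eqref{eq:theta} says that $\theta$ is an eigenfunction with eigenvalue $1$.
Together with the strong maximum principle and the Hopf lemma, this shows that
\emph{a nonlaminar wave has $\mu_1=1$ if and only if it is monotone, possibly
after a shift by $L$.}

Let $\w$ consist of the monotone waves and the laminar flows with $\mu_1=1$. The
following is the precise form of Theorem~\ref{thm:intro}(b),(c).

\begin{theorem}\label{thm:main}
The set $\w$ contains exactly one laminar flow. Let $\cm$ be its connected
component in $\w$, and let $\cm_0\subset\cm$ be its connected component among the
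waves of $\w$ with $u<0$ in $\overline\Omega$.
\begin{enumerate}
\item If $N\le1/50$, then $\cm=\cm_0$ and $\inf_{\cm}\qc=0$.
\item If $N\ge10^6$, then $\cm$ contains overturning waves. Moreover, $q$ has a
positive lower bound that is uniform over $\overline\Omega$ and over $\cm_0$, and
the closure of $\cm_0$ in $\w$ contains a wave whose surface has a vertical
tangent.
\end{enumerate}
\end{theorem}

The continuum of \cite{cs} is contained in $\cm_0$. We divide the proof into
a priori bounds, compactness and continuation.

\begin{lemma}[A priori bounds]\label{lem:bounds}\hfill
\begin{enumerate}
\item Every wave in $\gr$ has $q\le c_*$, $H\le c_*^2/2g$, $\yr\ge m/c_*$ and
$Q>\qt(\lambda_0)$.
\item There is a constant $d_*$ such that $\yr\le d_*$ for every wave in $\gr$.
\item Exactly one laminar flow has $\mu_1=1$. Its parameter $\lambda^*$ lies in
$(2E,\lambda_0)$.
\end{enumerate}
\end{lemma}

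\begin{proof}
(a) Let $q_0(p),h_0(p)$ be the speed and height of the streamline $\psi=p$ at
$x=0$, and let $q_1(p),h_1(p)$ be those at $x=L$. Since $\theta\ge0$ in
$\Omega^+$, \eqref{eq:CR} shows that $W$ is nondecreasing along the path that
runs down from the crest, along the bed, and up to the trough. Hence
$q_0\le q_1$, and
\[
  h_0(p)-h_1(p)=H-\int_0^p\Big(\frac1{q_0}-\frac1{q_1}\Big)\le H .
\]
By Theorem~\ref{thm:pressure}(a) we have $\qr^2>2E$. Moreover, with
$\alpha^2=\qr^2-2\Gamma(p)$, we have $q_1\le\alpha$ and $q_0^2\ge\alpha^2-2gH$.
It follows that
\[
  q_1-q_0\le\frac{2gH}{\alpha}\le\frac{2gH}{\sqrt{\qr^2-2E}} .
\]
The flow force $\int(P+u^2)\,dy$ has the same value at $x=0$ and $x=L$, by the
divergence theorem. On these lines $P+u^2=gY+\frac12q^2-\Gamma(\psi)$. Therefore
\[
  \frac H4(\qc^2+\qr^2)
  =\frac12\int_0^m(q_1-q_0)\,dp+\int_0^m\gamma\,(h_0-h_1)\,dp
  \le H\bigg(\frac{gm}{\sqrt{\qr^2-2E}}+E\bigg).
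\]
If $\qr^2>8E$, this gives $\qr^3\le16gm/\sqrt3<10gm$. So $\qr\le c_*$ in any
case. Since $q^2\le W\le\qr^2$, the bounds on $q$, $H$ and $\yr=\int_0^mdp/q_1$
follow. Finally, $q_1<\alpha$ for $0<p<m$ by the strict inequality in
Theorem~\ref{thm:pressure}(a). Thus $\yr>h(0;\qr^2)$, and
$Q>\qt(\qr^2)\ge\qt(\lambda_0)$.

(b) Consider a wave in $\gr$, or a laminar flow with $\lambda\le c_*^2$. Let
$K(p)$ be the integral of $q\,ds$ along the streamline $\psi=p$ in
$\overline{\Omega^+}$. By the divergence theorem $K$ is nonincreasing, and it is
constant on $[\ell,m]$. The length of $S^+$ is at most $L+H$, so
$K(0)\le c_*(L+c_*^2/2g)$. The function $y\mapsto\int_0^L\psi(x,y)\,dx$ is concave
and nonnegative on $[0,\yr]$, with value $mL$ and slope $-K(m)$ at $y=0$. So
$K(m)\le mL/\yr$. By the coarea formula,
\[
  \iint_{\Omega^+}q^2=\int_0^mK(p)\,dp
  \le\ell c_*\Big(L+\frac{c_*^2}{2g}\Big)+\frac{m^2L}{\yr}.
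\]
Now take $\zeta=\sin(\pi x/L)\min(1,y/\yr)$ in \eqref{eq:rayleigh}. Since
$(\sin\theta/\theta)\,ds\ge\cos\theta\,ds=dx$ on $S^+$, we obtain
\[
  \frac{gL}2\,\mu_1\le\Big(\frac{\pi^2}{L^2}+\frac1{\yr^2}\Big)
  \bigg[\ell c_*\Big(L+\frac{c_*^2}{2g}\Big)+\frac{m^2L}{\yr}\bigg].
\]
By \eqref{eq:long} there is a $d_*$ such that $\mu_1<1$ whenever $\yr>d_*$. This
proves (b), because waves in $\gr$ have $\mu_1=1$.

(c) For a laminar flow, separation of variables gives $\mu_j=\nu_j(\lambda)$,
where
\begin{equation}\label{eq:nu}
  \nu_j(\lambda)=\min_{f(m)=0}\frac1{gf(0)^2}
  \int_0^m\Big(q^3f'^2+\frac{j^2\pi^2}{L^2}\,qf^2\Big)dp,\qquad j\ge0 .
\end{equation}
These numbers are continuous in $\lambda$ and strictly increasing in both
$\lambda$ and $j$. By the proof of (b), $\nu_1<1$ for $\lambda$ near $2E$. Since
$\nu_0=1/(g\int_0^mq^{-3}dp)$, we also have
$\nu_1(\lambda_0)>\nu_0(\lambda_0)=1$.
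\end{proof}

For $\kappa>0$, let $\w_\kappa$ be the set of waves in $\w$ that do not overturn
and have $\qc\ge\kappa$.

\begin{lemma}[Compactness]\label{lem:compact}
Every sequence in $\w_\kappa$ has a subsequence that converges, with all
derivatives, to a wave in $\w_\kappa$.
\end{lemma}

\begin{proof}
We may assume that the sequence lies in $\gr$. Constants below are independent of
the wave. Choose $p_0\in(0,m)$ with $2\Gamma(p_0)\le\kappa^2/2$. In the layer
$D=\{0<\psi<p_0\}$ we have $\kappa^2/2\le q^2\le c_*^2$, by
Theorem~\ref{thm:pressure}(a) and Lemma~\ref{lem:bounds}.

Let $\chi$ be the periodic harmonic function in $D$ that equals $\psi$ on $\pa D$.
The function $\psi$ is superharmonic, while $e^{A\psi}$ is subharmonic in $D$ for
$A=1+2\max\gamma/\kappa^2$. Hence
\[
  p_0\,\frac{e^{A\psi}-1}{e^{Ap_0}-1}\le\chi\le\psi .
\]
It follows that $|\nabla\chi|$ lies between two positive constants on $\pa D$.
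Together with its harmonic conjugate, $\chi$ maps $D$ conformally onto a strip of
width $p_0$. Let $Z$ be the inverse map. Then $\log|Z'|=-\log|\nabla\chi|\circ Z$
is harmonic and periodic, so it is uniformly bounded. The period in the strip
lies between two positive constants, because the length of $S^+$ is between $L$
and $L+H$.

The function $\hat\psi=\psi\circ Z$ is constant on each side of the strip. On the
side $\Sigma$ that corresponds to $S$ it satisfies the Bernoulli condition. Thus
\[
  \Delta\hat\psi=-\gamma(\hat\psi)|Z'|^2,\qquad
  |Z'|=\frac{|\nabla\hat\psi|}{\sqrt{2gY\circ Z}}\quad\text{on }\Sigma .
\]
The first equation bounds $\hat\psi$ in $C^{1,1/2}$. In the second, $2gY\circ Z$ is
uniformly Lipschitz and at least $\kappa^2$. So $\log|Z'|$ is bounded in
$C^{0,1/2}(\Sigma)$, and by Privalov's theorem $\log Z'$ is bounded in $C^{0,1/2}$
near $\Sigma$. Repeating the argument with Schauder estimates, on slightly thinner
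strips, we gain one derivative at each step. Hence all derivatives of $S$ with
respect to arclength are uniformly bounded.

By Lemma~\ref{lem:bounds}, a subsequence of the surfaces converges smoothly to a
regular curve above the bed, and $Q$ converges. On a half period the limit has
$0\le\theta\le\pi/2$, with $\theta=0$ at both ends, so it is simple. By Schauder
estimates the stream functions converge smoothly as well, along a further
subsequence. The limit satisfies \eqref{eq:signs} and all of \eqref{eq:ww} except
possibly \eqref{eq:nostag}, and it has $q\ge\kappa$ on $S$.

Now $u\le0$ solves $\Delta u+\gamma'(\psi)u=0$ and is not identically zero, so
$u<0$ in $\Omega$. If $u$ vanished at a point of $B$, the Hopf lemma would give
$u_y<0$ there. But $u_y=-\gamma(m)=0$ on $B$. So \eqref{eq:nostag} holds. By
continuity the limit has $\mu_1=1$ and $\theta\ge0$ in $\Omega^+$, and therefore
it lies in $\w_\kappa$.
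\end{proof}

The height function of \cite{cs} breaks down at a vertical tangent. To get past
that point we measure the displacement of the streamlines along slightly tilted
lines. We use the following form of the global bifurcation theorem, due to Shi and
Wang \cite[Theorem~4.3]{shiwang}.

\begin{quote}
Let $\mathcal X,\mathcal Y$ be Banach spaces, let $V\subset\R\times\mathcal X$ be
open and connected, and let $F\colon V\to\mathcal Y$ be $C^2$. Suppose that
$F(\lambda,0)=0$ whenever $(\lambda,0)\in V$, and that $F_w$ is Fredholm of index
zero throughout $V$. Suppose also that the kernel of $F_w(\lambda^*,0)$ is spanned
by $w^*\ne0$, and that $F_{\lambda w}(\lambda^*,0)w^*$ is not in its range. Then
the zeros of $F$ near $(\lambda^*,0)$ are the line $w=0$ and a curve
$w=sw^*+o(s)$. The component of $(\lambda^*,0)$ in the closure in $V$ of
$\{F=0,\ w\ne0\}$ either is not compact or contains a point $(\lambda,0)$ with
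$\lambda\ne\lambda^*$.
\end{quote}

\begin{lemma}[Continuation]\label{lem:cont}\hfill
\begin{enumerate}
\item The set $\cm$ is not contained in any $\w_\kappa$.
\item If $\cm_0$ is contained in some $\w_\kappa$, then its closure contains a wave
whose surface has a vertical tangent.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bounds} there is a constant $M$ such that $Q/g<M$ for all waves
in $\w$ that do not overturn. Put $\varepsilon=L/(4\pi M^2)$. Let $\mathcal X$ be
the space of functions $w\in C^{3,1/2}(\R\times[0,m])$ that are even and
$2L$-periodic in the first variable $X$ and vanish at $p=m$. For
$2E<\lambda<\lambda_0$ and $w\in\mathcal X$ with $\max|w|<M$, set
\begin{gather*}
  a=w(0,0)-w(L,0),\qquad \tau(X)=\big(\varepsilon a\sin(\pi X/L),\,1\big),\\
  \Phi(X,p)=\big(X,h(p;\lambda)\big)+w(X,p)\,\tau(X).
\end{gather*}
The pairs $(\lambda,w)$ for which $\Phi$ is a diffeomorphism onto its image form
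an open set. Let $V$ be the component that contains the pairs $(\lambda,0)$.
Define $\psi$ by $\psi\circ\Phi=p$, and let
\[
  F(\lambda,w)=\Big(\big(\Delta\psi+\gamma(\psi)\big)\circ\Phi,\
  \big(\tfrac12|\nabla\psi|^2+gy-\qt(\lambda)\big)\circ\Phi\big|_{p=0}\Big).
\]
This is a smooth map from $V$ into the even periodic functions in
$C^{1,1/2}\times C^{2,1/2}$, and $F(\lambda,0)=0$.

By the choice of $\varepsilon$, we have $\Phi_X=(\beta,0)+w_X\tau$ with $\beta>1/2$.
Hence $\tau$ is transverse to the streamlines, and $|\theta|<\pi$. The principal
parts of the two components of $F_w\dot w$ are $-(\tau\cdot\nabla\psi)\Delta\dot w$
and $-(\tau\cdot\nabla\psi)\nabla\psi\cdot\nabla\dot w$, with derivatives taken in
$x$ and $y$. The dependence on $a$ contributes an operator of rank one. So $F_w$ is
a compact perturbation of a uniformly elliptic operator with oblique and Dirichlet
boundary conditions, and is Fredholm of index zero. By elliptic regularity, the
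zeros of $F$ are smooth symmetric waves. Replacing $w(X,p)$ by $w(X+L,p)$ shifts
the wave by $L$.

The tilt is quadratic in $w$. Up to nonvanishing factors, $F_w(\lambda,0)$ is
therefore the usual linearized operator
\[
  \dot w\mapsto\Big((q^3\dot w_p)_p+q\dot w_{XX},\
  (q^3\dot w_p+g\dot w)\big|_{p=0}\Big).
\]
It has a kernel in the mode $\cos(j\pi X/L)$ exactly when $\nu_j(\lambda)=1$. At
$\lambda^*$ this happens only for $j=1$, and the kernel is spanned by
$w^*=f(p)\cos(\pi X/L)$, where $f$ is the minimizer in \eqref{eq:nu}. The operator
is symmetric, and the $\lambda$-derivative of its quadratic form at $w^*$ is
\[
  \iint\Big(\frac{3q}2(w^*_p)^2+\frac1{2q}(w^*_X)^2\Big)\,dX\,dp>0 .
\]
So the transversality condition holds. Let $\mathcal K$ be the component given by
the bifurcation theorem.

We claim that $\mu_1=1$ on $\mathcal K$. This is a closed condition. Near a
solution with $\mu_1=1$ we have $\mu_2>1$, and so every nearby nonlaminar solution
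has $\mu_1=1$. There are no laminar solutions near a nonlaminar one. The only
laminar solution with $\mu_1=1$ is $(\lambda^*,0)$, and the other points of
$\mathcal K$ near it lie on the local curve and are not laminar. So the condition
is also open in $\mathcal K$, which proves the claim. In particular, $\mathcal K$
contains no other point $(\lambda,0)$, and hence it is not compact. Assign to each
point of $\mathcal K$ its wave, shifted by $L$ if $\theta<0$ in $\Omega^+$. This
defines a continuous map of $\mathcal K$ into $\w$, whose image is connected and
therefore lies in $\cm$.

Suppose that this image lies in $\w_\kappa$, and take a sequence $(\lambda_n,w_n)$
in $\mathcal K$. By the shift symmetry we may assume that $\theta_n\ge0$ in
$\Omega_n^+$, so that $a_n=H_n$. By Lemma~\ref{lem:compact} we may also assume that
the waves converge smoothly to a wave in $\w_\kappa$. This wave has
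$Q>\qt(\lambda_0)$, so $\lambda_n$ tends to some $\lambda\in(2E,\lambda_0)$. For
each $p$, the segments
\[
  t\mapsto\big(X,h(p;\lambda)\big)+t\,\tau(X),\qquad|t|<M,
\]
formed with $a=H$, foliate the strip $|y-h(p;\lambda)|<M$. This strip contains the
limiting streamline $\psi=p$, since both $y$ and $h(p;\lambda)$ lie in $[0,Q/g)$.
The streamline is transverse to the segments, because
\[
  \mathbf n\cdot\tau=\varepsilon H\sin(\pi X/L)\sin\theta+\cos\theta>0
  \quad\text{for }0\le X\le L .
\]
Here we have used $0\le\theta\le\pi/2$, together with the fact that $\theta=0$ when
$X=0$, $X=L$ or $H=0$. By the implicit function theorem $w_n$ converges smoothly to
some $w$ with $\max|w|<M$. The corresponding $\Phi$ is a bijection onto
$\overline\Omega$. Its Jacobian does not vanish, since $\Phi_X\ne0$,
$\nabla\psi\cdot\Phi_X=0$ and $\nabla\psi\cdot\Phi_p=1$. So $(\lambda,w)\in V$, and
$\mathcal K$ is compact. This contradiction proves (a).

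For (b), apply the bifurcation theorem in the component $V_0$ of
$V\cap\{\max u<0\}$ that contains the pairs $(\lambda,0)$. We obtain a noncompact
continuum whose image lies in $\cm_0$. The preceding paragraph shows that its
closure in $V$ is compact. The closure therefore contains a point of $\pa V_0$,
where $\max u=0$, that is, $\max|\theta|=\pi/2$. By \eqref{eq:theta} this maximum
is attained on $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is Lemma~\ref{lem:bounds}(c).

(a) By Theorem~\ref{thm:slope} below, every wave has $|\theta|<73^\circ$. So
$\cm=\cm_0$, and Lemma~\ref{lem:cont}(a) gives $\inf_\cm\qc=0$.

(b) Let $\kappa^2=\frac12\Gamma(p_*)$. If no wave in $\cm$ overturned,
Theorem~\ref{thm:gap} would give $\cm\subset\w_\kappa$, contrary to
Lemma~\ref{lem:cont}(a). Theorem~\ref{thm:gap} does apply to $\cm_0$, so
$\cm_0\subset\w_\kappa$. The uniform lower bound on $q$ now follows from
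Lemma~\ref{lem:compact}, and the vertical tangent from Lemma~\ref{lem:cont}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weak}]
H\"older's inequality gives $N\le g^{-2/3}\|\gamma\|_{L^3}$, so the first statement
follows from Theorem~\ref{thm:slope}. For the second, fix a smooth $\gamma_0\ge0$
on $[0,\infty)$ that vanishes on $[1,\infty)$ and has integral $1$, and let
\[
  \gamma(p)=10^6g^{2/3}\ell^{-1/3}\gamma_0(p/\ell).
\]
Then $E=10^6(g\ell)^{2/3}$, so $N\ge10^6$. Condition \eqref{eq:long} holds for small
$\ell$, and Theorem~\ref{thm:main}(b) applies. The norm $\|\gamma\|_{L^r}$ is a
constant multiple of $\ell^{1/r-1/3}$, which tends to zero with $\ell$ if $r<3$.
\end{proof}

In this example $\lambda^*$ tends to its irrotational value as $\ell\to0$, by
\eqref{eq:nu}. The underlying current is therefore uniform except for a change in
speed of order $\ell^{2/3}$ across a layer of thickness of order $\ell$. We can also
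say when the overturning occurs. By Theorem~\ref{thm:slope} the waves are inclined at
less than $73^\circ$ as long as $\qc^2\ge100E$. By Theorem~\ref{thm:gap} they become
vertical before $\qc^2$ falls to $\frac12\Gamma(p_*)$. Both thresholds are of order
$\ell^{2/3}$. So the waves overturn when the crest is nearly stagnant, at the stage
where an irrotational wave would be forming its corner.

It would be interesting to know how far the waves in Theorem~\ref{thm:main}(b)
overturn before a stagnation point appears. Our argument gives no information
about this.

\section{Bound on the slope for periodic and solitary waves}\label{sec:slope}

Here $\gamma(m)$ is arbitrary, and we assume neither symmetry nor monotonicity. By a
\emph{solitary} wave we mean a solution of \eqref{eq:ww} for which $S$ is a graph for
large $|x|$, and for which the height of $S$, $\psi$ and $\nabla\psi$ converge
uniformly to those of a laminar flow as $x\to\pm\infty$. In that case
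$\qc=\inf_Sq$.

\begin{theorem}\label{thm:slope}
Suppose that a periodic or solitary wave satisfies
\begin{equation}\label{eq:small}
  100\,\Gamma(p)\le\max\big\{\qc^2,\,(3gp)^{2/3}\big\}\quad\text{for }0\le p\le m .
\end{equation}
Then $\pa_nP\le-\frac3{10}g$ on $S$, and
$|\theta|\le\arccos\frac3{10}<73^\circ$ in $\overline\Omega$. Condition
\eqref{eq:small} holds for every wave if $N\le1/50$.
\end{theorem}

\begin{proof}
The last statement follows from $3^{2/3}>2$. Both sides of the inequality in
Theorem~\ref{thm:pressure}(c) vanish on $S$, where $\pa_n\psi=-\sqrt{2gY}$. Comparing
their normal derivatives gives the bound on $\pa_nP$. By \eqref{eq:W} and
\eqref{eq:CR},
\[
  q^2\pa_s\theta=g\cos\theta+\pa_nP\le g\big(\cos\theta-\tfrac3{10}\big)
  \quad\text{on }S .
\]
Suppose that $\theta$ takes a value $\theta_0$ with $\cos\theta_0<3/10$ at a point of
$S$. Since $\theta$ can cross this value only downward, we have $\theta>\theta_0$ at
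all earlier points and $\theta<\theta_0$ at all later ones. This is impossible if
$\theta$ is periodic, or if it tends to zero at both ends of $S$. So
$\cos\theta\ge3/10$ on $S$, and hence $|\theta-2\pi j|\le\arccos\frac3{10}$ on $S$ for
some integer $j$.

For a solitary wave, clearly $j=0$. For a periodic wave with $j\ne0$, the Hopf lemma
applied to \eqref{eq:theta} would give $\theta_y$ a strict sign on $B$. This cannot
happen, because $2q^2\theta_y=W_x$ has mean zero there. So $j=0$ in both cases, and
the maximum principle extends the bound to $\overline\Omega$.
\end{proof}

\section{Inequalities on the pressure}\label{sec:pressure}

The waves in this section need not be symmetric and may overturn. Since
$2P=2gY-W$ and $q^2=W-2\Gamma(\psi)$, bounds on $P$, $W$ and $q$ are interchangeable.
Part (a) of the next theorem is the first of the pressure inequalities in
\cite[Section~5]{sw}.

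\begin{theorem}\label{thm:pressure}
For every periodic wave the following hold in $\overline\Omega$.
\begin{enumerate}
\item $\qc^2\le W\le\qr^2$. Both inequalities are strict in $\Omega$ unless $S$ is
flat.
\item $q^2\le2gY+(6N+3)(g\psi)^{2/3}$.
\item If \eqref{eq:small} holds, then
$P\ge\dfrac{3}{10}\,\dfrac{g\psi}{\sqrt{2gY}}$. This is also true for solitary waves.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:CR} we have $\dv(q^{-2}\nabla W)=0$. Since
$\nabla q^2=\nabla W-2\gamma\nabla\psi$, this gives
\begin{equation}\label{eq:Weq}
  q^2\Delta W=|\nabla W|^2-2\gamma\,\nabla W\cdot\nabla\psi\ \text{ in }\Omega,
  \qquad W=2gY\ \text{ on }S,\qquad W_y=0\ \text{ on }B .
\end{equation}

(a) This follows from the strong maximum principle and the Hopf lemma.

(b) For $0<p\le m$ let
\[
  J(p)=\int_p^m\frac{\gamma(s)}s\,ds,\qquad
  f(p)=2\Gamma(p)+2pJ(p)+(4gp)^{2/3}.
\]
Then $f(0^+)=0$, and
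\[
  0<pf'(p)=2pJ(p)+\tfrac23(4gp)^{2/3},\qquad f''(p)<-\frac{2\gamma(p)}p .
\]
We claim that $U=W-2gY-f(\psi)$ is nonpositive. It vanishes on $S$, and
$U_y=2g+f'q>0$ on $B$. So a positive maximum would be attained in $\Omega$. At such a
point $q^2>2\psi J+(4g\psi)^{2/3}$, which implies
\[
  f'\le\frac{q^2}\psi,\qquad \frac{4g}q\le\frac{q^2}\psi .
\]
Also $\nabla W=2g\nabla Y+f'\nabla\psi$ there, so \eqref{eq:Weq} gives
$\Delta W\ge-4g\gamma/q-2\gamma f'$. Since $\Delta(f(\psi))=f''q^2-\gamma f'$, we get
\[
  \Delta U\ge-f''q^2-\gamma f'-\frac{4g\gamma}q
  >\gamma\Big(\frac{2q^2}\psi-f'-\frac{4g}q\Big)\ge0,
\]
which is impossible at a maximum. Thus $q^2\le2gY+2\psi J(\psi)+(4g\psi)^{2/3}$. An
integration by parts gives
\[
  J(p)\le\frac{\Gamma(m)}m+\int_p^m\frac{\Gamma(s)}{s^2}\,ds\le3Ng^{2/3}p^{-1/3},
\]
and (b) follows because $4^{2/3}<3$.

(c) Choose the unit of time so that $2g=1$. Let $I(p)=\int_0^p\Gamma$ and
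\[
  G(Y,\psi)=Y-\tfrac3{10}\,\psi Y^{-1/2}-4I(\psi)Y^{-3/2}.
\]
Since $2P=Y-W$, it suffices to prove that $W\le G(Y,\psi)$. The function $G$ is
strictly increasing in $Y$ and tends to infinity with it. Let $t\ge0$ be the least
number such that $W\le G(Y+t,\psi)$ in $\overline\Omega$, and suppose that $t>0$. In
the periodic case equality holds at some point. For a solitary wave we first apply the
periodic result to the laminar flow at infinity, which also satisfies
\eqref{eq:small}. This shows that $W-G(Y+t,\psi)$ stays below a negative constant for
large $|x|$, so again equality holds at some point. That point is not on $S$, where
$W=Y<Y+t$.

From now on we write $Y$ for $Y+t$. Then $q^2\le W\le Y$ everywhere, and $\qc^2\le Y$.
Integrating $|\psi_y|\le Y^{1/2}$ upward from any point until $S$ is reached, we find
$\psi\le\frac23Y^{3/2}$. So \eqref{eq:small} gives $\Gamma(\psi)\le Y/100$. As
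$I(\psi)\le\psi\Gamma(\psi)$, we have
\[
  a:=\frac\psi{Y^{3/2}}\le\frac23,\qquad b:=\frac{\Gamma(\psi)}Y\le\frac1{100},\qquad
  e:=\frac{I(\psi)}{Y^{5/2}}\le\frac1{150}.
\]
The partial derivatives of $G$ therefore satisfy
\begin{gather*}
  1\le G_Y=1+0.15a+6e\le1.14,\qquad 0<-Y^{1/2}G_\psi=0.3+4b\le0.34,\\
  G_{YY}\le0,\qquad 0<Y^{3/2}G_{Y\psi}=0.15+6b\le0.21,\qquad
  G_{\psi\psi}=-4\gamma Y^{-3/2}.
\end{gather*}
At the point of equality,
\[
  1\ge\frac{q^2}Y=1-0.3a-4e-2b\ge\frac34 .
\]
This point is not on $B$, because there $\pa_y(W-G)=G_Y+G_\psi q\ge0.66>0$. So it is an
interior maximum of $W-G$. At that point $\nabla W=G_Y\nabla Y+G_\psi\nabla\psi$, whence
$|\nabla W|\ge0.66$, and \eqref{eq:Weq} gives
\[
  q^2\Delta W\ge0.66^2-2\gamma G_Yq-2\gamma G_\psi q^2 .
\]
On the other hand,
\[
  q^2\Delta G
  =q^2\big(G_{YY}-2G_{Y\psi}\psi_y+G_{\psi\psi}q^2-\gamma G_\psi\big)
  \le0.42-4\gamma q^4Y^{-3/2}-\gamma G_\psi q^2 .
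\]
Subtracting, and using $G_\psi<0$, we obtain
\[
  q^2\Delta(W-G)\ge\big(0.66^2-0.42\big)
  +\gamma q\Big(4\big(\tfrac34\big)^{3/2}-2.28\Big)>0 .
\]
This is impossible at a maximum. Hence $t=0$.
\end{proof}

Strauss and Wheeler \cite[Section~5]{sw} proved that an overturning wave has a pressure
sink, and deduced that it contains either a stagnation point or a point where
$g+\gamma u<0$. The waves of Theorem~\ref{thm:main}(b) show that the second alternative
can occur without the first.

\end{document}
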